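\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bn}{\bar{\mathfrak{n}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}

\begin{document}

\title[Equidistribution of automorphic Poisson integrals]{Quantum unique ergodicity with a power saving for Poisson integrals on bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact quotient of an irreducible tube type domain of rank at least three, we prove that the solutions of the Hua system equidistribute at a polynomial rate as the eigenvalue grows. The result holds for every cocompact lattice and every solution, and no Hecke operator is used. The proof also applies to Poisson integrals over real Grassmannians, in particular to Speh lifts of Maass forms.
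\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega=G/K$ be an irreducible bounded symmetric domain of dimension $n$ and rank $r$. By the Helgason conjecture, proved in \cite{KK}, the joint eigenfunctions on $\Omega$ are the Poisson integrals of hyperfunctions on the maximal boundary. A much smaller class comes from the Shilov boundary $S$, through the transforms
$$\mathcal P_sf(gK)=\int_K e^{-\langle s\rho_0+\rho_1,H_1(g^{-1}k)\rangle}f(k)\,dk,\qquad s\in\mathbb C .$$
For tube type domains and generic $s$, including all non-real $s$, this class is the solution space of the second-order Hua system. This is due to Shimeno \cite{Sh}, after Hua \cite{Hua} and Johnson and Kor\'anyi \cite{JK}. The non-tube case was treated by Koufany and Zhang \cite{KZ}.

Boussejra \cite{Bo}, and Boussejra and Koufany \cite{BK}, showed that for $\Re(s)$ large enough the $L^p$ norm of $f$ can be read off from the size of $\mathcal P_sf$. The solutions that occur in the spectrum of a compact quotient $\Gamma\backslash\Omega$ fall outside their range, since $s$ is then purely imaginary, with finitely many exceptions. We call these solutions \emph{Hua eigenfunctions}, and we ask how their mass is distributed when $|s|\to\infty$. For the disc the Hua system is the eigenvalue equation of the Laplacian, and the question is the quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS}.

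The known cases of that conjecture rely on Hecke operators. Lindenstrauss \cite{Li} proved it for Hecke eigenfunctions on compact arithmetic surfaces. Silberman and Venkatesh \cite{SV} treated certain higher rank quotients and regular spectral parameters, and Silberman \cite{Si} constructed microlocal lifts for singular parameters. Without Hecke operators, Anantharaman and Silberman \cite{AS} obtained a Haar component of the limit measures. Equidistribution of non-tempered forms was studied by Zhang \cite{Zh} for degenerate Eisenstein series, by J\"a\"asaari, Lester and Saha \cite{JLS} for Saito--Kurokawa lifts under the generalized Riemann hypothesis, and by de Faveri and Shem-Tov \cite{FS} for lifts to hyperbolic $4$-manifolds. Polynomial rates have been obtained for special families from subconvexity bounds, see for example \cite{Sa}. For Hecke--Maass forms on the modular surface a logarithmic rate was proved recently \cite{E1,E2}.

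Our main result (Theorem \ref{main}) is the following. \emph{Let $\Omega$ be of tube type and of rank $r\ge3$, and let $\Gamma$ be any cocompact lattice in $G$. There are $C,\kappa>0$ such that every Hua eigenfunction $F$ with parameter $s$ and $\|F\|_2=1$ satisfies
$$\Big|\int_{\Gamma\backslash\Omega}f\,|F|^2-\int_{\Gamma\backslash\Omega}f\Big|\le C(1+|s|)^{-\kappa}\|f\|_{C^1}$$
for all $f\in C^1(\Gamma\backslash\Omega)$, the volume being normalized to one.} Nothing is assumed on multiplicities, and $F$ need not be a Hecke eigenfunction. We know of no earlier polynomial rate of this kind.

The same statement is proved for Poisson integrals over the Grassmannian of $p$-planes in $\R^{p+q}$, where $p\ge3$ and $q\ne2$. For $p=q$, infinite sequences of such eigenfunctions on a fixed compact quotient arise from the Speh representations attached to Maass forms \cite{MW}, transferred to a division algebra of degree $2p$ \cite{Ba}. On tube domains, Hua eigenfunctions are the analogues for Maass forms of Ikeda's lifts \cite{Ik}. Their occurrence is governed by Arthur's multiplicity formula, for which see \cite{CZ} in the case of anisotropic unitary groups. We neither prove nor use these existence statements.

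The proof has three steps. In Section \ref{packets} we lift $|F|^2$ to a measure on $\Gamma\backslash G$ that is almost invariant under the whole Levi factor $L$ of the Shilov parabolic. Lifts of this type come from \cite{Li,SV,Si}. Their description by wave packets, and the idea of combining them with unipotent dynamics, appear in Nelson and Venkatesh \cite{NV}. In Section \ref{nonconc} we deduce from the uncertainty principle that the lift has positive dimension transversally to $L$. The limit object used there is a kind of two-microlocal measure \cite{Fe}, and a covariant observable in the sense of \cite{Ho}. In Section \ref{equi} we show that any such measure is polynomially close to Haar measure. Here we follow the effective form of Ratner's argument \cite{Ra} due to Einsiedler, Margulis and Venkatesh \cite{EMV}. Their spectral gap and closing lemma are not available for our measures, and are replaced by Lemma \ref{ergodic} and Proposition \ref{frostman}.

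The exponent $\kappa$ is not explicit, because Section \ref{nonconc} argues by compactness. Domains of rank two, non-tube domains and non-compact quotients are not covered.

\section{Preliminaries}

Let $G$ be a connected simple Lie group with trivial centre, and let $\mathfrak g=\mathfrak k+\mathfrak p$ be a Cartan decomposition, with involution $\theta$. Let $X_0\in\mathfrak p$ be such that $\ad X_0$ has eigenvalues $-2,0,2$, with eigenspaces
$$\mathfrak g=\bn\oplus\mathfrak l\oplus\fn .$$
Both $\fn$ and $\bn$ are abelian. Let $P_1=M_1A_1N$ be the parabolic subgroup with Lie algebra $\mathfrak l+\fn$, so that $A_1=\exp\R X_0$ and $S=G/P_1=K/K_1$. Define $H_1(g)\in\R X_0$ by $g\in KM_1\exp(H_1(g))N$. Put $n=\dim\fn$, and let $\rho_1(X_0)=n$ and $\rho_0(X_0)=r$, where $r$ is the real rank. We extend $\rho_0,\rho_1$ by zero on the Killing orthogonal of $X_0$. For a tube type domain, $X_0$ is the element of \cite[\S2]{BK} and $S$ is the Shilov boundary.

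Let $L$ be the identity component of $M_1A_1$. Let $M$ be the analytic subgroup with Lie algebra $\fm=[\mathfrak l,\mathfrak l]$, and put $\fr=\bn\oplus\fn$. We call $X,X'\in\fm$ \emph{adjacent} if they are the images of the matrix units $E_{12},E_{13}$ under an embedding $\mathfrak{sl}_3(\R)\to\fm$. This relation is symmetric. We assume throughout:

\begin{itemize}
\item[(A)] The $\fm$-modules $\fn$ and $\bn$ are irreducible and not isomorphic.
\item[(B)] $\fm$ is generated by a finite set $\mathcal X$, with at least two elements, which is connected for the adjacency relation.
\end{itemize}
Since $\bn$ is dual to $\fn$, it follows from (A) that $\fr$ has no nonzero $\fm$-fixed vector.

\begin{lemma}\label{examples}
Conditions {\rm(A)} and {\rm(B)} hold for the Shilov boundary of an irreducible tube type domain of rank $r\ge3$. They also hold for $G=PSL_{p+q}(\R)$ and the Grassmannian of $p$-planes, if $p\ge3$ and either $q=1$ or $q\ge3$.
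\end{lemma}

\begin{proof}
In the tube case $\fn$ is a simple Euclidean Jordan algebra, and $\fm$ is one of $\mathfrak{sl}_r(\R)$, $\mathfrak{sl}_r(\mathbb C)$, $\mathfrak{sl}_r(\mathbb H)$, $\mathfrak e_{6(-26)}$, acting irreducibly \cite{FK}. The restricted roots of $\fm$ are the $\frac12(\beta_i-\beta_j)$, and the weights of $\fn$ are the $\frac12(\beta_i+\beta_j)$. The element of $\fm$ on which the $\beta_i$ take the values $r-1,-1,\dots,-1$ has largest eigenvalue $r-1$ on $\fn$ and $1$ on $\bn$. This gives (A).

Let $X,X''$ be nonzero root vectors for roots making the angle $2\pi/3$. Together with suitable multiples of $\theta X,\theta X''$ they satisfy Serre's relations for $\mathfrak{sl}_3(\R)$. Hence $[X,X'']$ is adjacent to both $X$ and $X''$. Thus all nonzero vectors of a root space lie in one connected component, and roots making the angle $\pi/3$ give the same component. As the root system is $A_{r-1}$ with $r\geq3$, all root vectors are connected. They generate $\fm$, and (B) follows.

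For Grassmannians (A) is clear, and the case $q=1$ of (B) is as above. For $q\ge3$, the pairs $(E_{ij},\pm E_{kl})\in\mathfrak{sl}_p\oplus\mathfrak{sl}_q$ are adjacent whenever their components are. The connected component of $(E_{12},E_{12})$ in this finite set involves every $E_{ij}$ and every $E_{kl}$, and it is stable under the change of sign. So it generates $\fm$.
\end{proof}

Fix a cocompact lattice $\Gamma$, and let $Y=\Gamma\backslash G$ with its invariant probability measure $dy$. We write $R(g)f(y)=f(yg)$, and $Xf$ for the corresponding derivatives, which define the norms $\|f\|_{C^k}$. Fix a compact symmetric neighbourhood $B$ of $e$ in $L$. The letters $C,c$ denote positive constants which may change from line to line. They never depend on the eigenfunction or on its parameter.

We shall use the equidistribution of horospheres in the following form.

\begin{lemma}[{\cite[Proposition 2.4.8]{KM}}]\label{horo}
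Let $\psi$ be a smooth compactly supported probability density on $\fn$ or on $\bn$. There are $\kappa_0>0$ and $k_0$ such that, for all $y\in Y$ and $\Lambda\ge1$,
$$\Big|\int\psi(Z)f(y\exp\Lambda Z)\,dZ-\int_Yf\Big|\le C\Lambda^{-\kappa_0}\|f\|_{C^{k_0}} .$$
\end{lemma}

The cited statement concerns the translates $y'\exp(Z)a^{-1}$, uniformly for $y'$ in a compact set. One takes $a\in A_1$ with $\Ad(a)Z=\Lambda Z$, and $y'=ya$.

\section{The Poisson transform and wave packets}\label{packets}

A \emph{Hua eigenfunction} with parameter $s$ is a $\Gamma$-invariant function $F=\mathcal P_sf$, where $f$ is a hyperfunction on $S$. We regard $F$ as a function on $Y$ and normalize it by $\|F\|_2=1$.

On $K_1$-invariant functions, $\mathcal P_s$ agrees with the Poisson transform of the maximal boundary at $\lambda_s=s\rho_0+\rho-\rho_1$ (see \cite{Sh,KZ}). So $F$ is a joint eigenfunction with the same eigenvalues as the spherical function $\mathcal P_s1$. Its Laplace eigenvalue $|\rho_0|^2s^2-|\rho_1|^2$ is real and non-positive. Hence $s$ is imaginary or lies in a bounded interval. Our estimates are trivial for bounded $s$, and $F$ may be replaced by $\bar F$. We therefore assume
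$$s=i\tau,\qquad \tau>0\text{ large},\qquad \ep=\tau^{-1/2}.$$

Let $\pi=\pi_s$ be the left translation action on functions satisfying $v(gman')=a^{-s\rho_0-\rho_1}v(g)$ for $man'\in M_1A_1N$. It is unitary for the norm
$$\|v\|^2=\int_K|v(k)|^2dk=\int_{\bn}|v(\exp x)|^2dx .$$
Helgason's criterion \cite{He} shows that the Poisson transform at $\lambda$ is injective if, for each positive root $\alpha$, the number $\langle\lambda,\alpha\rangle$ is either non-real or non-negative. This applies to $\lambda_s$, so the constant function $1\in L^2(S)$ is cyclic for $\pi$. The functions $\langle R(g)F,F\rangle$ and $\langle\pi(g)1,1\rangle$ are both equal to $\mathcal P_s1$. Consequently there is an isometry
$$\iota:L^2(S)\to L^2(Y),\qquad \iota\,\pi(g)=R(g)\,\iota,\qquad \iota1=F .$$

Put $\mathcal D=C_c^\infty(\bn)$. Define a unitary map $J:L^2(\bn)\to L^2(S)$ by $Ju(\exp\ep x)=\ep^{-n/2}u(x)$, and let
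$$\Phi=\iota J .$$
For $u\in\mathcal D$ the function $\Phi u$ is smooth. The pairing $\langle\xi,x\rangle=\rho_0([\xi,x])$ between $\fn$ and $\bn$ is a multiple of the Killing form. For $l\in L$ and $W=b+\xi\in\bn\oplus\fn$, put
$$U(l)u(x)=|\det\Ad(l)|_{\bn}|^{-1/2}u(\Ad(l^{-1})x),$$
$$U(W)u(x)=e^{i\langle\xi,x-b\rangle}u(x-b),\qquad g_W=\exp(\ep b)\exp(\ep\xi).$$
With a suitable normalization of $dW$, Fourier inversion gives
\begin{equation}\label{repro}
u=\int_{\fr}\langle u,U(W)v\rangle\,U(W)v\,dW\qquad(u,v\in\mathcal D,\ \|v\|=1).
\end{equation}
The coefficient decreases rapidly and vanishes for large $b$, so the integral converges in $\mathcal D$. The same formula holds with $U(W)^{-1}$ in place of $U(W)$. In what follows, $b$ always stays in a bounded set.

\begin{lemma}\label{cov}
Let $u$ range over a bounded subset of $\mathcal D$.
\begin{itemize}
\item[$(i)$] There is a unitary character $\chi$ of $L$ such that $R(l)\Phi u=\chi(l)\Phi U(l)u$.
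\item[$(ii)$] If $|\xi|\le1/\ep$, then $R(g_W)\Phi u=\Phi(U(W)u+e_W)$, where $e_W$ is supported in a fixed compact set and
$$\|e_W\|_{C^k}\le C_k\,\ep^2(1+|W|)^{k+2}.$$
The same holds with $g_W^{-1}$ and $U(W)^{-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part $(i)$ follows from the definitions, as does $J^{-1}\pi(\exp\ep b)J=U(b)$. Put $\eta=\ep^2\xi$. For $x$ in a compact set,
$$\exp(-\eta)\exp(x)=\exp(x')\,l\,n',$$
with $x'=x+O(|\eta|)$, $l=\exp(-[\eta,x]+O(|\eta|^2))\in L$ and $n'\in N$. These estimates hold with all derivatives in $x$. Conjugating by an element of $A_1$ gives $\exp(-\ep\xi)\exp(\ep x)\in\exp(\ep x')\,lN$. Since $\tau\ep^2=1$, we obtain
$$J^{-1}\pi(\exp\ep\xi)Ju(x)=e^{i\langle\xi,x\rangle}\Big(u(x)+O_{C^k}\big(\ep^2(1+|\xi|)^2\big)\Big).$$
This function is supported in a fixed compact set, and $(ii)$ follows.
\end{proof}

Fix a unit vector $u_0\in\mathcal D$. The \emph{lift} of $F$ is the probability measure
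$$\mu_F=|\Phi u_0|^2\,dy .$$

\begin{proposition}\label{invariance}
For $l\in B$ and $f\in C^1(Y)$,
$$|\mu_F(R(l)f)-\mu_F(f)|\le C\ep\|f\|_{C^1}.$$
\end{proposition}

\begin{proof}
Let $Q=\Phi^*f\Phi$ and $u=U(l^{-1})u_0$. By Lemma \ref{cov}$(i)$ we have to compare $\langle Qu,u\rangle$ with $\langle Qu_0,u_0\rangle$. Since $\|R(g_W^{-1})f-f\|_\infty\le C\ep|W|\,\|f\|_{C^1}$, Lemma \ref{cov}$(ii)$ gives
$$\langle QU(W)u_0,u\rangle=\langle Qu_0,U(W)^{-1}u\rangle+O\big(\ep(1+|W|)^C\|f\|_{C^1}\big).$$
For $|\xi|>1/\ep$ this estimate is trivial. Multiply it by $\langle u,U(W)u_0\rangle=\langle U(W)^{-1}u,u_0\rangle$ and integrate in $W$. By \eqref{repro}, the left side gives $\langle Qu,u\rangle$ and the main term on the right gives $\langle Qu_0,u_0\rangle$.
\end{proof}

\begin{proposition}\label{lift}
If $f\in C^1(Y)$ is right $K$-invariant, then
$$\Big|\mu_F(f)-\int_Yf|F|^2\Big|\le C\ep\|f\|_{C^1}.$$
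\end{proposition}

\begin{proof}
We may take $f$ real with $\|f\|_{C^1}\le1$. The self-adjoint operator $Q=\iota^*f\iota$ commutes with $K$, and
\begin{equation}\label{comm}
\|[\pi(X),Q]\|\le C|X|\qquad(X\in\mathfrak g).
\end{equation}
We have $Q1=q_0\cdot1$, where $q_0=\int f|F|^2$. Let $\Delta=-\sum Z_k^2$ be the Casimir operator of $K$ on $S$. It is elliptic and commutes with $Q$. We claim that every joint eigenvalue $(\lambda,q)$ of $(\Delta,Q)$ satisfies
\begin{equation}\label{slope}
|q-q_0|\le C(1+\sqrt\lambda)/\tau .
\end{equation}

For $X\in\mathfrak p$ we have $\pi(X)=\pi_0(X)+i\tau m_X$. Here $\pi_0(X)$ is a first-order operator independent of $\tau$, and $m_X(k)=\rho_0(\Ad(k^{-1})X)$. Choose a basis $X_i$ of $\mathfrak p$ so that the functions $m_i=m_{X_i}$ satisfy $\sum m_i^2=1$. They embed $S$ into a sphere.

\emph{Bounded $\lambda$.} For a fixed $K$-finite function $v$, the vector $Qv$ stays bounded in a fixed finite dimensional space. So \eqref{comm} gives $[m_i,Q]v=O_v(1/\tau)$. By induction on the degree, $(Q-q_0)v=O_v(1/\tau)$ for every polynomial $v$ in the $m_i$. These polynomials exhaust the $K$-finite functions. This proves \eqref{slope} for $\lambda\le\lambda_0$, for any fixed $\lambda_0$.

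\emph{Large $\lambda$.} Let $v$ be a unit joint eigenvector with eigenvalue $(\lambda,q)$. The sum over $i$ of the joint spectral measures of the vectors $m_iv$ is a probability measure $\mathbb P$ on pairs $(\lambda',q')$. We have
$$[\Delta,m_i]v=(\Delta m_i)v-2\sum_k(Z_km_i)(Z_kv).$$
Since $\sum m_i^2=1$, and the $dm_i$ span the cotangent spaces, it follows that
$$|\mathbb E(\lambda'-\lambda)|\le C,\qquad \mathbb E(\lambda'-\lambda)^2\ge c\lambda-C .$$
Moreover $|\lambda'-\lambda|\le C(1+\sqrt\lambda)$ on the support of $\mathbb P$, as one sees from the Casimir operator of the tensor product of $\mathfrak p$ with the $\lambda$-eigenspace. Hence there are $c_1>0$ and $\lambda_0$ such that
$$\mathbb P(\lambda'\le\lambda-c_1\sqrt\lambda)\ge c_1\qquad(\lambda>\lambda_0).$$

Let $\Pi$ be the spectral projection of $Q$ for the set $|q'-q|>C_1/\tau$. By \eqref{comm} we have $\|(Q-q)\pi(X_i)v\|\le C$, and therefore
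$$\|\Pi m_iv\|\le C/C_1+C(1+\sqrt\lambda)/\tau .$$
If $C_1$ is large and $\sqrt\lambda\le c_2\tau$ with $c_2$ small, then $\mathbb P(|q'-q|>C_1/\tau)<c_1$. So there is a joint eigenvalue with $\sqrt{\lambda'}\le\sqrt\lambda-c_1/2$ and $|q'-q|\le C_1/\tau$. After $O(\sqrt\lambda)$ such steps we reach the range $\lambda\le\lambda_0$. This proves \eqref{slope} for $\sqrt\lambda\le c_2\tau$, and beyond that range it is trivial.

Thus $\|(Q-q_0)v\|\le C\tau^{-1}\|v\|_{H^1(S)}$ for all $v$. As a function on $S$, $Ju_0$ is a normalized bump of width $\ep$ multiplied by $e^{i\tau\rho_0(H_1(\exp x))}$, where $|x|\le C\ep$. The differential of $H_1(\exp x)$ vanishes at $x=0$, because $\bn\subset\mathfrak k+\fn$. Hence $\|Ju_0\|_{H^1}\le C(\ep^{-1}+\tau\ep)\le C/\ep$, and the proposition follows.
\end{proof}

\section{Non-concentration of the lift}\label{nonconc}

The aim of this section is the following estimate.

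\begin{proposition}\label{frostman}
There is $\alpha>0$ such that, for every Hua eigenfunction $F$ and every $\delta\in[\ep,1]$,
$$\mu_F\otimes\mu_F\,\{(y,\,y\exp(z)l):\ z\in\fr,\ |z|\le\delta,\ l\in B\}\le C\delta^\alpha .$$
\end{proposition}

If it failed, the rescaled relative position of two nearby points would measure a position and its conjugate momentum at the same time. We begin by showing that this is impossible.

Let $\mathcal H=L^2(\bn)\otimes L^2(\bn)$. We let $U(l)$ act diagonally on $\mathcal H$, and put $U(W_1,W_2)=U(W_1)\otimes U(W_2)$. Let $\bar\fr$ be the compactification of $\fr$ by the sphere of directions.

\begin{lemma}\label{uncertainty}
There is no positive linear map $E$ from $C(\bar\fr)$ to the bounded operators on $\mathcal H$ such that $E(1)=I$ and, for all $l\in L$ and $W_1,W_2\in\fr$,
\begin{align}
U(l)^*E(f)U(l)&=E(f\circ\Ad l),\label{covL}\\
U(W_1,W_2)^*E(f)U(W_1,W_2)&=E\big(f(\cdot+W_1-W_2)\big).\label{covW}
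\end{align}
\end{lemma}

\begin{proof}
Such a map extends to a positive operator valued measure with the same covariance. Translations fix the sphere at infinity pointwise, and the operators $U(W_1,W_2)$ act irreducibly. So the restriction of $E$ to that sphere is a finite scalar measure, and it is $M$-invariant by \eqref{covL}. By Poincar\'e recurrence for the unipotent flows $\exp tX$, $X\in\mathcal X$, it is carried by directions of $\fm$-fixed vectors. There are none, so $E$ is carried by $\fr$.

Let $P$ and $P'$ be the marginals of $E$ on $\bn$ and $\fn$. For $g\in C_0(\bn)$, the operator $P(g)$ commutes with all modulations. It is therefore multiplication by a function $k_g(x_1,x_2)$. Covariance under translations shows that $k_g$ is uniformly continuous and that
$$k_g(x_1,x_2)=\int g(w+x_1-x_2)\,d\gamma(w),$$
where $\gamma$ is the probability measure defined by $\gamma(g)=k_g(0,0)$. By \eqref{covL} applied to $A_1$, the measure $\gamma$ is invariant under dilations, so it is the point mass at $0$. Thus $P$ is the spectral measure of $x_1-x_2$. After a Fourier transform, the same argument shows that $P'$ is the spectral measure of $-i(\partial_{x_1}-\partial_{x_2})$.

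For Borel sets $Z\subset\bn$ and $Z'\subset\fn$, we have $0\le E(Z\times Z')\le P(Z)$ and $0\le E(Z^c\times Z')\le I-P(Z)$. Both operators therefore commute with the projection $P(Z)$, and so does their sum $P'(Z')$. But $x_1-x_2$ and $\partial_{x_1}-\partial_{x_2}$ do not commute.
\end{proof}

Choose $\delta_0>0$ so that $(z,l)\mapsto\exp(z)l$ is a local diffeomorphism for $|z|\le2\delta_0$. Define $\Psi_u$, for $u$ in the algebraic tensor product $\mathcal D\otimes\mathcal D$, by
$$\Psi_{u_1\otimes u_2}(y,z)=\Phi u_1(y)\,\Phi u_2(y\exp z).$$
For $0<\alpha\le1$, put
$$\|\Psi\|_\alpha^2=\int_Y\int_{|z|\le\delta_0}(\ep+|z|)^{-\alpha}|\Psi(y,z)|^2\,dz\,dy .$$
We have the exact identities
\begin{align}
\Psi_{U(l)u}(y,z)&=\chi(l)^{-2}\,\Psi_u(yl,\Ad(l^{-1})z),\label{exactL}\\
\Psi_{u_1\otimes u_2}(y,z)&=\Psi_{u_2\otimes u_1}(y\exp z,-z).\label{swap}
\end{align}
The changes of variables in both of them preserve $dy\,dz$.

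\begin{lemma}\label{twobody}
Let $u_1,u_2$ range over a bounded subset of $\mathcal D$.
\begin{itemize}
\item[$(i)$] $\Psi_{u_1\otimes u_2}$ is bounded in $L^2(Y\times\{|z|\le2\delta_0\})$.
\item[$(ii)$] For $|W|\le c/\ep$ we have, in $L^2(Y\times\{|z|\le\delta_0\})$,
$$\Psi_{u_1\otimes U(W)u_2}(y,z)=\chi_W(z)\Psi_{u_1\otimes u_2}(y,z')+O\big(\ep(1+|W|)^C\big).$$
Here $|\chi_W|=1$, and $z\mapsto z'$ is a diffeomorphism onto its image, with Jacobian $1+O(\ep|W|)$ and
$$z'=z+\ep W+O(\ep|W||z|+\ep^2|W|^2).$$
Neither $\chi_W$ nor $z'$ depends on $u_1,u_2$.
\item[$(iii)$] $\|\Psi_{u_1\otimes u_2}\|_\alpha\le C\big(\|\Psi_{u_0\otimes u_0}\|_\alpha+1\big)$, uniformly in $\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D\in\mathcal U(\mathfrak l)$. By Lemma \ref{cov}$(i)$, the $D$-derivative of $l\mapsto\Phi(U(l)u)(y\exp z)$ has modulus $|\Phi(U(D)u)(y\exp(z)l)|$. The map $(z,l)\mapsto y\exp(z)l$ has bounded multiplicity on compact sets, and $\Phi$ is an isometry. Sobolev's inequality in the variable $l$ therefore gives, for every $y$ and some fixed $k$,
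\begin{equation}\label{trace}
\int_{|z|\le2\delta_0}\big\|l\mapsto\Phi(U(l)u)(y\exp z)\big\|_{C^1(B)}^2\,dz\le C\|u\|_{C^k}^2 ,
\end{equation}
provided $u$ is supported in a fixed compact set. This implies $(i)$.

For $(ii)$, write $\exp(z)g_W=\exp(z')l$. Then $z'$ has the stated properties, and $l=l(z,W)$ is within $C\ep|W|$ of $e$. By Lemma \ref{cov},
$$\Phi(U(W)u_2)(y\exp z)=\chi(l)\,\Phi(U(l)u_2)(y\exp z')-\Phi e_W(y\exp z).$$
By \eqref{trace}, we may drop the last term and replace $U(l)$ by the identity, at the cost of the stated error.

For $(iii)$, note that the weight is at most $\ep^{-1}$, and that $\ep+|z'|\le C(1+|W|)(\ep+|z|)$. So $(i)$ and $(ii)$ give
$$\|\Psi_{u_1\otimes U(W)u_0}\|_\alpha\le C(1+|W|)^C\big(\|\Psi_{u_1\otimes u_0}\|_\alpha+1\big)$$
for $|W|\le c/\ep$. For larger $W$ the same bound follows directly from \eqref{trace}. Integrating by means of \eqref{repro}, we can replace $u_2$ by $u_0$. By \eqref{swap}, the same can then be done for $u_1$.
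\end{proof}

\begin{proof}[Proof of Proposition \ref{frostman}]
We may assume $\delta\le\delta_0$. By Lemma \ref{cov}$(i)$, the measure to be estimated is at most
$$C\sup_{l\in B}\int_Y\int_{|z|\le\delta}|\Psi_{u_0\otimes U(l)u_0}|^2\le C\delta^\alpha\sup_{l\in B}\|\Psi_{u_0\otimes U(l)u_0}\|_\alpha^2 .$$
By Lemma \ref{twobody}$(iii)$, it is enough to find $\alpha>0$ for which $\|\Psi_{u_0\otimes u_0}\|_\alpha$ is bounded independently of $F$.

Suppose that there is none. Then for each $j$ there is an eigenfunction $F_j$ with
$$\mathcal N_j:=\|\Psi_{u_0\otimes u_0}\|_{1/j}\ge j .$$
By Lemma \ref{twobody}$(i)$ we have $\mathcal N_j^2\le C\ep_j^{-1/j}$, so $\ep_j\to0$. Fix a free ultrafilter. For $f\in C(\bar\fr)$ and $u,v\in\mathcal D\otimes\mathcal D$, put
$$\langle E(f)u,v\rangle=\lim_j\ \mathcal N_j^{-2}\int_Y\int_{|z|\le\delta_0}f(z/\ep_j)\,(\ep_j+|z|)^{-1/j}\,\Psi_u\overline{\Psi_v}\,dz\,dy .$$
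By Lemma \ref{twobody}$(iii)$ these forms are well defined, and continuous in each factor of $u$ and $v$. They are positive when $f\ge0$. By Lemma \ref{twobody}$(i)$, the region $|z|\ge\delta$ contributes nothing to the limit, for any fixed $\delta>0$.

Make the change of variables of \eqref{exactL}, or that of Lemma \ref{twobody}$(ii)$ with $W$ fixed. It multiplies $\ep_j+|z|$ by a factor bounded above and below. So it multiplies the weight by $1+o(1)$, because the exponent $1/j$ tends to zero. In the second case, the uniform continuity of $f$ on $\fr$ gives
$$f(z/\ep_j)=f(z'/\ep_j-W)+o(1)\qquad\text{as }|z|+\ep_j\to0 .$$
The error term of Lemma \ref{twobody}$(ii)$ has weighted norm $O(\ep_j^{1/2})$. Using \eqref{swap} for the first factor, we conclude that the forms $E(f)$ satisfy \eqref{covL} and \eqref{covW}.

In particular $E(1)$ is invariant under all $U(W_1,W_2)$. A continuous sesquilinear form on $\mathcal D$ that is invariant under translations and modulations is a multiple of the $L^2$ product, by the kernel theorem. Applying this in each factor, and using the normalization at $u_0\otimes u_0$, we get $\langle E(1)u,v\rangle=\langle u,v\rangle$. By positivity, each $E(f)$ extends to a bounded operator on $\mathcal H$. This contradicts Lemma \ref{uncertainty}.
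\end{proof}

\section{Equidistribution}\label{equi}

Let $\ep>0$ be small. We say that a probability measure $\nu$ on $Y$ is \emph{$\ep$-invariant} if
$$|\nu(R(l)f)-\nu(f)|\le C_0\,\ep\|f\|_{C^1}\qquad(l\in B).$$
From now on, constants may depend on $C_0$. Writing $m\in M$ as a product of $O(1+\log\|\Ad m\|)$ elements of $B$ by means of the Cartan decomposition, we obtain
\begin{equation}\label{long}
|\nu(R(m)f)-\nu(f)|\le C\ep\|\Ad m\|^C\|f\|_{C^1}.
\end{equation}

\subsection{An ergodic theorem for almost invariant measures}
For $X\in\mathcal X$ and an interval $I$, put
$$A_I^Xf=\frac1{|I|}\int_IR(\exp tX)f\,dt .$$
The next lemma adapts the classical $SL_2(\R)\ltimes\R^2$ argument (see \cite{HT}). It uses only amenable subgroups. This allows us to apply Calder\'on's transference \cite{Ca}, although $M$ does not act on $L^2(\nu)$.

\begin{lemma}\label{ergodic}
There is $c_0\in(0,1)$ with the following property. Let $\nu$ be $\ep$-invariant and let $T=\ep^{-c_0}$. If $X,X'\in\mathcal X$, and $I,I'\subset[0,T]$ are intervals of length at least $\ell\ge1$, then
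$$\|A_I^Xf-A_{I'}^{X'}f\|_{L^2(\nu)}\le C\ell^{-1/4}\|f\|_{C^2}.$$
\end{lemma}

\begin{proof}
By (B) it suffices to treat adjacent elements. So let $SL_3(\R)$ act on $Y$ through a homomorphism to $M$, with $X=E_{12}$ and $X'=E_{13}$. The operators $A=A_I^X$ and $A'=A_{I'}^{X'}$ commute. By symmetry it is enough to prove, for $\|f\|_{C^2}\le1$, that
\begin{equation}\label{half}
\|(1-A')Af\|_{L^2(\nu)}\le C\ell^{-1/4}.
\end{equation}
All the errors coming from \eqref{long} below are $O(\ep T^C)$. We choose $c_0$ so small that they are $O(1/T)$.

\emph{Transference.} Let $V=\R E_{13}+\R E_{23}$. Let $H$ be either the Heisenberg group $\exp(\R X)\exp V$ or the motion group $SO(2)\exp V$. Let $\mathcal B\subset H$ be the set of $h_0\exp v$ with $|v|\le T^4$, where $h_0=\exp tX$ with $|t|\le T^2$ in the first case and $h_0\in SO(2)$ in the second. Then $|\mathcal B\mathcal B|\le C|\mathcal B|$.

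Let $k$ be a complex measure on $\mathcal B$ of total variation at most $T^C$, and let $\|k\|_{\rm op}$ be its norm in the regular representation of $H$. For every $y$,
$$\int_{\mathcal B}|R(k)f(yh)|^2dh\le\|k\|_{\rm op}^2\int_{\mathcal B\mathcal B}|f(yh)|^2dh .$$
Integrating against $\nu$ and using \eqref{long}, we get
\begin{equation}\label{transfer}
\|R(k)f\|_{L^2(\nu)}\le C\big(\|k\|_{\rm op}+T^{-1/2}\big)\|f\|_{C^1}.
\end{equation}

\emph{Decomposition.} Let $\zeta=(\zeta_1,\zeta_2)$ be the coordinates dual to $(E_{13},E_{23})$. For a multiplier $\sigma$, write $\sigma(D)=\int_V\check\sigma(v)R(\exp v)\,dv$. Let $\phi$ be a smooth bump function equal to $1$ on the unit disc, and let $\omega=\ell^{-1/2}$. Decompose
$$1=\sigma_0+\sigma_1+\sigma_2+\sigma_3,\qquad\sigma_0(\zeta)=\phi(T^2\zeta),\quad\sigma_3(\zeta)=1-\phi(\zeta/T).$$
Here $\sigma_1,\sigma_2$ are bounded and supported in the remaining annulus, the first in $|\zeta_1|\ge\omega|\zeta|$ and the second in $|\zeta_1|\le2\omega|\zeta|$. We can take their derivatives of order $j$ to be $O(T^{3j})$. Their kernels then satisfy $|\check\sigma(v)|\le C_jT^2(1+|v|/T^3)^{-j}$. They can therefore be truncated to $|v|\le T^4$ with an error $O(1/T)$ in $L^1$.

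The two extreme terms are small in the supremum norm:
$$\|\sigma_3(D)f\|_\infty\le C/T,\qquad\|(1-A')\sigma_0(D)f\|_\infty\le C/T .$$
The first bound holds because $f$ is Lipschitz. The second holds because $\check\sigma_0$ varies at scale $T^2$, and $A'$ translates it by at most $T$.

Consider $\sigma_1$ in a unitary representation of the Heisenberg group. The vector $R(\exp tX)\sigma_1(D)\varphi$ has $V$-spectrum in the set where $\zeta_2/\zeta_1$ is within $1/\omega$ of $\pm t$, for a fixed sign. Two such vectors are orthogonal when $|t-t'|>2/\omega$. Hence
$$\|A\sigma_1(D)\|_{\rm op}\le C(\omega\ell)^{-1/2}=C\ell^{-1/4}.$$

For $\sigma_2$, let $Z$ generate $SO(2)$. Then
$$f=\int_0^\infty e^{-t}R(\exp(-tZ))(f+Zf)\,dt=R(k_1)(f+Zf),$$
where $k_1$ is a bounded function on $SO(2)$. The regular representation of the motion group is a direct integral of representations on $L^2$ of the circle. In each of them $R(k_1)$ maps $L^2$ boundedly to $L^\infty$, and $\sigma_2(D)$ is multiplication by a bounded function supported on a set of measure $O(\omega)$. Hence
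$$\|\sigma_2(D)R(k_1)\|_{\rm op}\le C\omega^{1/2}=C\ell^{-1/4}.$$

By \eqref{transfer}, both $A\sigma_1(D)f$ and $\sigma_2(D)f$ have norm $O(\ell^{-1/4})$ in $L^2(\nu)$. By Jensen's inequality and \eqref{long}, applying $A$ or $A'$ to these functions increases their squared norms by at most $O(1/T)$. Summing the four terms gives \eqref{half}.
\end{proof}

\subsection{Almost invariant measures of positive dimension}

\begin{theorem}\label{rigid}
For every $\alpha>0$ there is $\kappa>0$ with the following property. Let $\mu$ be an $\ep$-invariant probability measure on $Y$ such that, for $\ep\le\delta\le1$,
\begin{equation}\label{dim}
\mu\otimes\mu\,\{(y,\,y\exp(z)l):\ z\in\fr,\ |z|\le\delta,\ l\in B\}\le C_0\delta^\alpha .
\end{equation}
Then $|\mu(f)-\int_Yf|\le C\ep^\kappa\|f\|_{C^1}$ for all $f\in C^1(Y)$.
\end{theorem}

\begin{proof}
Let $T$ be as in Lemma \ref{ergodic}. Let $d\ge1$ bound the degrees of the polynomials $e^{t\ad X}$, $X\in\mathcal X$. Put
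$$\vt=\ep^{c'},\qquad\ell=\vt^{-14},\qquad\delta=\vt^{15d+2},\qquad\delta'=T^{-1/2}.$$
We choose $c'>0$ so small that $\ell\le T$, $\delta'<\delta$ and $\delta^{-\dim G}\delta'^{\,\alpha}\le\vt^2$.

Let $\mu_1$ and $\nu$ be the averages of the translates of $\mu$ by $B$ and by $B^2$, with respect to Haar measure on $L$. Both differ from $\mu$ by $O(\ep\|f\|_{C^1})$ on a test function $f$. So both are $\ep$-invariant, with a larger constant.

\emph{Step 1. Generic points.} Let $\nu_y^{X,I}$ be the probability measure $f\mapsto A_I^Xf(y)$. Fix $X_*\in\mathcal X$, and put $\nu_y=\nu_y^{X_*,[0,\ell]}$. A \emph{window} is either $[0,\ell]$, or an interval $[(1+\vt)^j,(1+\vt)^{j+1}]\subset[0,T]$ of length at least $\ell$. There are $O(\vt^{-2})$ windows.

Choose $k$ so large that the Sobolev space $H^k(Y)$ has an orthonormal basis $(f_i)$ with $\sum\|f_i\|_{C^2}^2<\infty$. Summing Lemma \ref{ergodic} over this basis gives
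$$\int\|\nu_y^{X,I}-\nu_y\|_{H^{-k}}^2\,d\nu(y)\le C\ell^{-1/2}=C\vt^7 .$$
Call $y$ \emph{generic} if $\|\nu_y^{X,I}-\nu_y\|_{H^{-k}}\le\vt^2$ for all $X\in\mathcal X$ and all windows $I$. By Chebyshev's inequality, the non-generic points have $\nu$-measure $O(\vt)$.

For generic $y$, the window $[0,\ell]$ gives
\begin{equation}\label{annX}
|\nu_y(Xf)|\le C\vt\|f\|_{C^{k+1}}\qquad(X\in\mathcal X),
\end{equation}
because $|\nu_y^{X,[0,\ell]}(Xf)|\le2\|f\|_\infty/\ell$.

\emph{Step 2. Nearby generic points.} Partition $Y$ into $O(\delta^{-\dim G})$ Borel cells of diameter at most $c\delta$. Choose $y_1$ according to $\mu$, and then $y_2$ according to $\mu$ conditioned on the cell of $y_1$. Then $y_2$ also has law $\mu$. We can write $y_2=y_1\exp(z_1)l$, with $z_1\in\fr$, $|z_1|\le Cc\delta$ and $l\in B$.

For a cell $\mathcal C$, let $p_{\mathcal C}$ be the $\mu\otimes\mu$-measure of the pairs in $\mathcal C\times\mathcal C$ with $|z_1|\le\delta'$. By \eqref{dim}, the probability that $|z_1|\le\delta'$ is at most
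$$\sum_{\mathcal C}\min\Big(\mu(\mathcal C),\frac{p_{\mathcal C}}{\mu(\mathcal C)}\Big)\le\sum_{\mathcal C}p_{\mathcal C}^{1/2}\le C\big(\delta^{-\dim G}\delta'^{\,\alpha}\big)^{1/2}\le C\vt .$$

Now choose $l_1$ uniformly in $B$, independently of $y_1,y_2$, and put
$$y=y_1l_1,\qquad y'=y_2l^{-1}l_1=y\exp z,\qquad z=\Ad(l_1^{-1})z_1 .$$
The law of $y$ is $\mu_1$, and the laws of $y$ and $y'$ are both at most $C\nu$. Therefore, outside a set of $\mu_1$-measure $O(\vt)$, the point $y$ is generic and there is a generic point $y'=y\exp z$ with
$$z\in\fr,\qquad c\delta'\le|z|\le\delta .$$
Fix such a pair. Since $\delta\ell^d\le\vt^2$, the two orbit segments defining $\nu_y$ and $\nu_{y'}$ stay close, and
\begin{equation}\label{close}
|\nu_y(f)-\nu_{y'}(f)|\le C\vt^2\|f\|_{C^1}.
\end{equation}

\emph{Step 3. Additional invariance.} As $\fr$ has no fixed vector, there is $X\in\mathcal X$ with $|[X,z]|\ge c|z|$. We have
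$$y'\exp tX=y\exp(tX)\exp z(t),\qquad z(t)=e^{-t\ad X}z\in\fr .$$
Let $t_0>0$ be the first time at which $|z(t_0)|=\vt$, and put $w=z(t_0)$. From $|z(t)|\le C\delta(1+t)^d$ we get $t_0\ge c\,\ell\,\vt^{-1-1/d}$. Markov's inequality for polynomials gives $|\dot z(t)|\le C\vt/t_0$ on $[0,t_0]$. At $t=0$ this yields $t_0\le C/\delta'\le T$.

Consequently there is a window $I\subset[(1-2\vt)t_0,t_0]$, and $z(t)=w+O(\vt^2)$ on $I$. Taylor's formula gives
$$\nu_{y'}^{X,I}(f)=\nu_y^{X,I}(f+wf)+O(\vt^2\|f\|_{C^2}).$$
By genericity and \eqref{close}, both measures may be replaced by $\nu_y$, with an error $O(\vt^2\|f\|_{C^{k+1}})$. For the unit vector $\hat w=w/\vt\in\fr$ we obtain
\begin{equation}\label{annw}
|\nu_y(\hat wf)|\le C\vt\|f\|_{C^{k+1}}.
\end{equation}

\emph{Step 4. Horospherical invariance.} Suppose that the $\fn$-component of $\hat w$ has norm at least $1/2$. Otherwise the $\bn$-component does, and the argument is the same. By (A) and Wedderburn's theorem, the associative algebra generated by $\ad\mathcal X$ on $\fr$ contains the projection onto $\fn$, and it can send any nonzero vector of $\fn$ to any other. By compactness, every unit vector of $\fn$ is thus a linear combination of brackets $[X_1,[\dots,[X_j,\hat w]]]$ with $X_i\in\mathcal X$, of bounded length and with bounded coefficients. From \eqref{annX} and \eqref{annw} we deduce, for a fixed $k'\ge k_0$, that
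$$|\nu_y(Zf)|\le C\vt|Z|\,\|f\|_{C^{k'}}\qquad(Z\in\fn).$$
Integrating along one-parameter subgroups, and applying Lemma \ref{horo},
\begin{align*}
\nu_y(f)&=\int\psi(Z)\,\nu_y(R(\exp\Lambda Z)f)\,dZ+O(\vt\Lambda^C\|f\|_{C^{k'}})\\
&=\int_Yf+O\big((\Lambda^{-\kappa_0}+\vt\Lambda^C)\|f\|_{C^{k'}}\big).
\end{align*}
Taking for $\Lambda$ a small power of $1/\vt$, we make the error $O(\vt^c\|f\|_{C^{k'}})$.

This holds outside a set of $\mu_1$-measure $O(\vt)$. On the other hand, by \eqref{long},
$$\int\nu_y(f)\,d\mu_1(y)=\mu(f)+O(T^{-1}\|f\|_{C^1}).$$
Hence $|\mu(f)-\int f|\le C\ep^c\|f\|_{C^{k'}}$. Smoothing $f$ at a scale equal to a small power of $\ep$ replaces the $C^{k'}$ norm by the $C^1$ norm, with a smaller exponent.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Assume {\rm(A)} and {\rm(B)}. In particular, $G/K$ may be any irreducible bounded symmetric domain of tube type and rank at least three, with $S$ its Shilov boundary. Let $\Gamma$ be a cocompact lattice in $G$. There are $C,\kappa>0$ such that, for every Hua eigenfunction $F$ with parameter $s$ and $\|F\|_2=1$, and every $f\in C^1(\Gamma\backslash G/K)$,
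$$\Big|\int_Yf\,|F|^2\,dy-\int_Yf\,dy\Big|\le C(1+|s|)^{-\kappa}\|f\|_{C^1}.$$
\end{theorem}

\begin{proof}
We may assume $s=i\tau$ with $\tau$ large. By Propositions \ref{invariance} and \ref{frostman}, the lift $\mu_F$ satisfies the hypotheses of Theorem \ref{rigid} with $\ep=\tau^{-1/2}$, and with $C_0$ and $\alpha$ independent of $F$. Proposition \ref{lift} transfers the conclusion from $\mu_F$ to $|F|^2dy$.
\end{proof}

\begin{corollary}
Under the same hypotheses there is $\kappa'>0$ such that the following hold for $|s|\ge1$.
\begin{itemize}
\item[$(i)$] The mean value of $|F|^2$ on every geodesic ball in $G/K$ with radius between $|s|^{-\kappa'}$ and $1$ is $1+O(|s|^{-\kappa'})$.
\item[$(ii)$] If $F,F'$ are orthonormal Hua eigenfunctions with the same parameter $s$, then $|\int_YfF\bar F'|\le C|s|^{-\kappa'}\|f\|_{C^1}$ for all $f\in C^1(\Gamma\backslash G/K)$.
\end{itemize}
\end{corollary}

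\begin{proof}
For $(i)$, approximate the indicator function of the ball from above and below, with a transition layer of relative width $|s|^{-\kappa'}$. Sum over $\Gamma$ and apply Theorem \ref{main}. For $(ii)$, apply the theorem to the functions $(F+i^jF')/\sqrt2$ and polarize.
\end{proof}

\end{document}
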